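\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\B{{\mathrm B}}
\def\set{{\mathcal S}}
\def\cl{{\mathcal C}}
\def\gen{{\mathcal L}}
\def\A{{\mathcal A}}
\def\en{{\mathcal E}}
\def\G{{\mathcal G}}
\def\T{{\mathcal T}}
\def\HH{{\mathcal H}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\av}{av}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The corrector on strongly correlated clusters]{Growth of the corrector for the random walk on strongly correlated percolation clusters}
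\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cl$ be the infinite cluster of random interlacements, of their vacant
set, or of a level set of the Gaussian free field on $\Z^d$, at any
supercritical value of the parameter. We show that the corrector of the
random walk on $\cl$ has oscillation $N^{1/2+o(1)}$ in a box of size $N$ if
$d=3$, at most $N^{o(1)}$ if $d=4$, and is stationary if $d\geq5$. We also
compute the dimension of the space of harmonic functions on $\cl$ of any
given polynomial growth, and obtain a polynomial rate in the quenched
central limit theorem.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq3$, and let $\set$ be one of the following random subsets of $\Z^d$:
\begin{enumerate}
\item[(I)] the random interlacements of \cite{Sz} at a level $u>0$;
\item[(V)] their complement, the vacant set, at a level $0<u<u_*$;
\item[(G)] the set $\{x:\Phi_x\geq\ell\}$, where $\Phi$ is the Gaussian free
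field and $\ell<h_*$.
\end{enumerate}
Here $u_*$ and $h_*$ are the percolation thresholds. With nearest neighbor
edges, $\set$ has almost surely a unique infinite cluster $\cl$. In all three
models, correlations decay like $|x|^{2-d}$.

Let $Y$ be the simple random walk on $\cl$ which jumps at rate one. Its
generator is
\[
\gen f(x)=\frac1{d_x}\sum_{y\in\cl,\ y\sim x}\big(f(y)-f(x)\big),
\]
where $d_x$ is the degree of $x$ in $\cl$, and $f$ is \emph{harmonic} if
$\gen f=0$. The \emph{corrector} is the function $\chi:\cl\to\R^d$ such that
$x\mapsto x+\chi(x)$ is harmonic and $\chi(x)=o(|x|)$. It exists and is unique
up to an additive constant, see \cite{PRS,Sa}. It measures how much the
cluster has to be deformed to make the walk a martingale, and its size is the
basic quantity in the homogenization of the walk. We write
\[
\osc_N\chi=\max\big\{|\chi(x)-\chi(y)|~:~x,y\in\cl\cap[-N,N]^d\big\}.
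\]
Our first theorem identifies the growth exponent in every dimension.

\begin{theorem}\label{thm:corrector}
Consider any of the models {\rm(I), (V), (G)}, and let $1\leq p<\infty$.
\begin{enumerate}[(a)]
\item If $d=3$, then $\E[(\osc_N\chi)^p]^{1/p}=N^{\frac12+o(1)}$ as $N\to\infty$.
\item If $d=4$, then $\E[(\osc_N\chi)^p]^{1/p}\leq N^{o(1)}$.
\item If $d\geq5$, then the additive constant can be chosen so that $\chi$ is
a translation covariant function of $\set$, and
$\E[|\chi(0)|^p;\,0\in\cl]<\infty$.
\end{enumerate}
\end{theorem}

On the way to it, we prove a Liouville theorem of every order and a
quantitative central limit theorem.

\begin{theorem}\label{thm:liouville}
In each of the three models, there are $\alpha\in(0,1)$ and a positive
definite matrix $\Sigma$ such that, with
$\A=\frac12\sum_{i,j}\Sigma_{ij}\partial_i\partial_j$, the following holds
almost surely.
\begin{enumerate}[(a)]
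\item For every integer $k\geq0$, the harmonic functions on $\cl$ with
$h(x)=o(|x|^{k+1})$ form a space of dimension
\[
\binom{d+k}{d}-\binom{d+k-2}{d},
\]
the same as in $\R^d$. Each of them satisfies $h(x)=p(x)+O(|x|^{k-\alpha})$ for
a homogeneous polynomial $p$ of degree $k$, possibly zero, with $\A p=0$.
Every such $p$ occurs.
\item If $0\in\cl$ and $Y_0=0$, then for all large $t$ and all convex Borel
sets $D\subset\R^d$,
\[
\big|\mathrm P_0[Y_t/\sqrt t\in D]-\mathcal N(0,\Sigma)(D)\big|\leq t^{-\alpha}.
\]
\end{enumerate}
\end{theorem}

The earlier homogenization results for these models are qualitative.
Procaccia, Rosenthal and Sapozhnikov \cite{PRS} proved that $\osc_N\chi=o(N)$
and deduced the quenched invariance principle. Sapozhnikov \cite{Sa},
building on \cite{Ba,BDKY}, proved Gaussian heat kernel bounds and showed that
the dimension in Theorem~\ref{thm:liouville}(a) is finite, and that harmonic
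functions of linear growth have dimension $d+1$. Both papers assume a local
uniqueness property, which was later established in the whole supercritical
phase for (G) in \cite{DGRS} and for (V) in \cite{GRS}. As far as we know, no
rate of convergence was available for any of the three models, at any value of
the parameter, and the dimension was not known for $k\geq2$.

For Bernoulli percolation, Theorem~\ref{thm:liouville}(a) is due to Armstrong
and Dario \cite{AD}, and a quantitative local limit theorem to Dario and Gu
\cite{DG}. Dario \cite{Da} showed that the increments of the corrector have
bounded moments for all $d\geq3$. These works rely on independence, and
Theorem~\ref{thm:corrector}(a) shows that the last result is false for our
models in dimension three. Our exponents agree with the bounds of
\cite{FO,GNO} for uniformly elliptic coefficients with the same decay of
correlations. Such bounds have been extended to some degenerate coefficients,
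for instance in \cite{AN,BK}, under moment conditions which do not allow the
coefficients to vanish.

\bigskip

One step of our proof parallels the approach of \v Cern\'y and Sapozhnikov \cite{CS} to
the mixing time on the range of a random walk. They place their graph between
two others. The smaller one provides connectivity, the larger one only a bound
on the density, and the deterministic isoperimetric inequality of \cite{Sa}
then controls every graph in between, up to constants. We show that
information of the same two kinds determines a Dirichlet energy up to a
polynomially small error.

For a configuration $\omega\in\{0,1\}^{\Z^d}$, let $\cl=\cl(\omega)$ be the
union of its infinite clusters. For $L\geq2$ and finitely supported
$g:\Z^d\to\R$, put
\begin{equation}\label{eq:J}
J_L^\omega(g)=\min_{v\in\ell^2(\cl)}\Big\{\sum_{\{x,y\}\text{ edge of }\cl}
(v(x)-v(y))^2+L^{-2}\sum_{x\in\cl}d_x\,(v(x)-g(x))^2\Big\}.
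\end{equation}
Let $\T_{L,\delta}$ be the set of $1$-Lipschitz functions on $\Z^d$ that
vanish outside $[-L^{1+\delta},L^{1+\delta}]^d$, and let $n(\omega,\omega')$ be
the number of sites in $[-4L^{1+\delta},4L^{1+\delta}]^d$ at which $\omega$ and
$\omega'$ differ.

\begin{theorem}\label{thm:comparison}
In each of the three models, there are $\theta\in(0,\frac12]$ and $C<\infty$
with the following property. For every $\delta\in(0,\frac1{10})$ there are
events $\G_{L,\delta}$, with $\P[\G_{L,\delta}^c]=O(L^{-k})$ for every $k$, such
that for all large $L$, all $\omega\in\G_{L,\delta}$, all
$\omega'\in\{0,1\}^{\Z^d}$ and all $g\in\T_{L,\delta}$,
\[
J_L^{\omega'}(g)\leq J_L^{\omega}(g)
+L^{d+C\delta}\Big(\frac{n(\omega,\omega')}{L^d}\Big)^{\theta}+1 .
\]
\end{theorem}

Since $J_L^\omega(g)$ increases with $\omega$, all configurations between a
typical one and a slightly denser one have nearly the same energy. Combined
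with concentration of measure in the Hamming distance, this shows that the
energy is nearly deterministic, which leads to Theorem~\ref{thm:liouville}. The
regularity of harmonic functions obtained there allows us to take $\theta=1$,
and this gives the upper bounds in Theorem~\ref{thm:corrector}. The lower bound
comes from comparing the correctors of two ordered configurations whose laws
are hard to tell apart.

Several tools are borrowed from the uniformly elliptic theory. The use of
Meyers' estimate together with a concentration inequality, and of a massive
approximation to the corrector, goes back to \cite{NS,GO}. The passage from
harmonic approximation to Liouville theorems follows \cite{AL} and
\cite[Chapter~3]{AKM}.

Section~\ref{sec:prelim} collects what we need about the models.
Theorems~\ref{thm:comparison}, \ref{thm:liouville} and \ref{thm:corrector} are
proved, in this order, in Sections~\ref{sec:comparison}--\ref{sec:corrector}.
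Constants $c,C$ may depend on $d$, the model and its level, and on fixed
auxiliary parameters. In an exponent $C\delta$, the constant never depends on
$\delta$. The scales $L$ and $N$ are large in terms of all fixed parameters, and
we round radii to integers without comment.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the $\ell^\infty$ norm and $|\cdot|_2$ for the Euclidean
norm, and put $\B(x,r)=\{y\in\Z^d:|x-y|\leq r\}$ and
$\cl(x,r)=\cl\cap\B(x,r)$. The maximum of $|v|$ and the oscillation of $v$ on
$\cl(x,r)$ are denoted by $\|v\|_{x,r}$ and $\osc_{x,r}v$, and $x$ is omitted if
$x=0$. A function on $\cl(x,r)$ is \emph{harmonic in $\B(x,r)$} if $\gen h=0$ on
$\cl(x,r-1)$. With $d_x=0$ for $x\notin\cl$, let
\[
\langle f,g\rangle=\sum_xd_xf(x)g(x),\qquad
\en(f,g)=\sum_{\text{edges of }\cl}\nabla f\,\nabla g=-\langle f,\gen g\rangle,
\]
where $\nabla$ is the increment along an edge. We write $\en(f)=\en(f,f)$, and
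$\en_D(f)$ for the same sum over the edges inside $D$.

A family of events indexed by a scale $L$ holds \emph{with overwhelming
probability} (w.o.p.) if the complements have probability at most $C_kL^{-k}$
for every $k$, uniformly in any further indices. We write $Z\prec a$ if for
every $\delta>0$, $|Z|\leq L^\delta a$ w.o.p. Both notions are preserved under
polynomially many intersections. By stationarity, an estimate which holds
w.o.p.\ at the origin therefore holds w.o.p.\ at all points of a box of
polynomial size.

\subsection{Regular boxes}

\begin{definition}\label{def:regular}
Let $K\geq4$ be an integer. The box $\B(x,r)$ is \emph{regular} if
\begin{enumerate}[(a)]
\item $|\cl(x,r)|\geq r^d/K$, and all finite clusters which meet $\B(x,r)$ have
diameter at most $r$;
\item $\min_{a}\sum_{y\in\cl(x,3r)}(f(y)-a)^2\leq Kr^2\,\en_{\B(x,Kr)}(f)$ for
all $f$;
\item $\osc_{x,r}h\leq(1-\frac1K)\osc_{x,Kr}h$ for all $h$ harmonic in $\B(x,Kr)$;
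\item from every point of $\cl(x,r)$, the expected exit time of $Y$ from
$\B(x,r)$ is at most $Kr^2$.
\end{enumerate}
\end{definition}

The next statement is where the isoperimetric inequality enters. It is a
reformulation of known results.

\begin{theorem}[\cite{DRS,PRS,Sa,DGRS,GRS}]\label{thm:regular}
In each of the three models there is $K$ such that, w.o.p.\ in $R$, all the
boxes $\B(0,r)$ with $r\geq R$ are regular. Moreover, almost surely on
$\{0\in\cl\}$, $Y_t/\sqrt t$ converges in law to a centered Gaussian vector with
a deterministic positive definite covariance.
\end{theorem}

We explain how to read this from the references. The three models satisfy the
assumptions {\bf P1}--{\bf P3}, {\bf S1}--{\bf S2} of \cite{DRS}; see
\cite[Section~1.2.2]{Sa} and, for {\bf S1} in the full supercritical phase,
\cite{DGRS} and \cite[Theorem~1.1 and Section~1.3]{GRS}. The central limit
theorem is then \cite[Theorem~1.1]{PRS}. Assumption {\bf S1} gives a point
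$y\in\cl(0,r/4)$ and the bound on finite clusters. By the chemical distance
estimate \cite[Theorem~1.10]{Sa}, $\cl(0,3r)$ lies in the ball of radius $Cr$
around $y$ for the graph distance of $\cl$. By \cite[Theorems~1.13
and~1.4]{Sa}, large balls for this distance have volume of order $r^d$ and
satisfy the weak Poincar\'e and elliptic Harnack inequalities. This gives
(a)--(c). By the heat kernel bound \cite[Theorem~1.15]{Sa}, from every point of
$\cl(0,r)$ the walk is outside $\B(0,r)$ at time $Cr^2$ with probability at
least $\frac12$, which gives (d). Each of the quoted statements holds above a
random scale which exceeds $t$ with probability at most
$Ce^{-c(\log t)^{1+c}}$, so a union bound applies.

From now on $\delta\in(0,\frac1{10})$, and
\[
\G_{L,\delta}=\big\{\B(x,r)\text{ is regular for all }|x|\leq L^2
\text{ and }r\geq L^\delta\big\}.
\]
This event has overwhelming probability.

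\begin{lemma}\label{l:osc}
Let $s,\tau\in(0,1)$. Assume that for all $r\in[r_0,R]$ the box $\B(x,r)$ is
regular, and $\osc_{x,\tau r}h\leq\tau^s\osc_{x,r}h$ for all $h$ harmonic in
$\B(x,r)$. Then for all $v:\cl\to\R$ and $r\in[r_0,R]$,
\begin{equation}\label{eq:osc}
\osc_{x,r}v\leq C(s,\tau)\Big(\frac rR\Big)^s
\big(\osc_{x,R}v+R^2\|\gen v\|_{x,R}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be harmonic in $\B(x,r)$ and equal to $v$ on
$\cl(x,r)\setminus\cl(x,r-1)$. By Dynkin's formula and
Definition~\ref{def:regular}(d), $|v-h|\leq Kr^2\|\gen v\|_{x,R}$. By the
maximum principle,
$\osc_{x,\tau r}v\leq\tau^s\osc_{x,r}v+2Kr^2\|\gen v\|_{x,R}$. We iterate this,
starting from $r=R$.
\end{proof}

Define $s_0\in(0,1)$ by $K^{-s_0}=1-\frac1K$. On $\G_{L,\delta}$, inequality
\eqref{eq:osc} thus holds with $s=s_0$ for all $|x|\leq L^2$ and
$L^\delta\leq r\leq R$.

We also use Caccioppoli's inequality: for every configuration, $r\geq1$ and
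$a\in\R$,
\begin{equation}\label{eq:cacc}
\en_{\B(x,r)}(v)\leq Cr^{-2}\sum_{y\in\cl(x,3r)}(v(y)-a)^2
+Cr^{d+2}\|\gen v\|_{x,2r}^2 .
\end{equation}
It follows by taking $w=v-a$ and $\eta(y)=(2-|y-x|/r)_+\wedge1$ in the identity
\[
\en(\eta w)=-\langle\gen w,\eta^2w\rangle
+\sum_{\{y,z\}\text{ edge of }\cl}w(y)w(z)(\eta(y)-\eta(z))^2 .
\]

\subsection{The resolvent}

Let $R_L=(1-L^2\gen)^{-1}$. This is the transition kernel of $Y$ at an
independent exponential time of mean $L^2$, and
$d_xR_L(x,y)=d_yR_L(y,x)$. If $P$ is the kernel of the discrete time walk, then
$R_L\leq L^{-2}\sum_ne^{-n/(2L^2)}P^n$. The Carne--Varopoulos bound
$P^n(x,y)\leq2\sqrt{d_y/d_x}\,e^{-|x-y|^2/(2n)}$, see \cite[Theorem~13.4]{LP},
gives for every configuration
\begin{equation}\label{eq:tails}
R_L(x,y)\leq Ce^{-\frac{|x-y|}{2L}},\qquad
\sum_yR_L(x,y)|x-y|^j\leq C(L\log L)^j\quad(j=1,2,3).
\end{equation}
Hence, if $g$ is $1$-Lipschitz and $v=R_Lg$, then
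\begin{equation}\label{eq:v}
\gen v=L^{-2}(v-g),\qquad |v-g|\leq CL\log L,\qquad \osc_{x,L}v\leq CL\log L.
\end{equation}
The minimum in \eqref{eq:J} is attained at $v=R_Lg$, and $J_L$ is the quadratic
form of
\begin{equation}\label{eq:bilinear}
J_L(f,g)=L^{-2}\langle f,g-R_Lg\rangle .
\end{equation}

\subsection{Concentration in the Hamming distance}

Let
\[
\gamma=\frac{d-2}2 .
\]

\begin{lemma}\label{l:hamming}
Let $F$ be a function of the configuration in $\B(0,L)$ which changes by at
most $1$ when one site is changed. Then $F-\E F\prec L^{d-\gamma}$, uniformly
in $F$.
\end{lemma}

\begin{proof}
Write $\B=\B(0,L)$, and let $G(\cdot,\cdot)$ be the Green function of the simple
random walk on $\Z^d$. Recall that $\max_x\sum_{y\in\B}G(x,y)\leq CL^2$.

In cases (I) and (V), the configuration in $\B$ is determined by the traces of
$M$ independent identically distributed random walks, where $M$ is Poisson
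with mean of order $L^{d-2}$, see \cite{Sz}. The time spent by one walk in $\B$
has exponential tails on the scale $L^2$. If we discard all traces with more
than $L^{2+\delta}$ points in $\B$, then w.o.p.\ $F$ does not change, and now
adding or replacing one walk changes $F$ by at most $2L^{2+\delta}$. By
McDiarmid's inequality, the modified $F$ is w.o.p.\ within
$L^{2+\gamma+2\delta}$ of its conditional mean given $M$. This mean is a
$2L^{2+\delta}$-Lipschitz function of $M$, and $M-\E M\prec L^{\gamma}$. Thus $F$
is w.o.p.\ within $CL^{d-\gamma+2\delta}$ of a constant. Since the oscillation of
$F$ is at most $|\B|$, the constant may be replaced by $\E F$.

In case (G), the Fourier transform of the covariance $G$ is at least
$\frac12$. We may therefore write
\begin{equation}\label{eq:split}
\Phi=\xi+\zeta,
\end{equation}
where the $\xi_x$ are i.i.d.\ $\mathcal N(0,\frac12)$ and $\zeta$ is an
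independent stationary Gaussian field. (A splitting of this type is used in
\cite{DGRS}.) By McDiarmid's inequality, $F-\E[F|\zeta]\prec L^{d/2}$. The
function $\E[F|\zeta]$ is $C$-Lipschitz in each $\zeta_x$, hence
$CL^{d/2}$-Lipschitz in $\ell^2(\B)$. The covariance matrix of $\zeta$ in $\B$ has
norm at most $CL^2$. By Gaussian concentration,
$\E[F|\zeta]-\E F\prec L^{d/2+1}=L^{d-\gamma}$.
\end{proof}

\begin{corollary}\label{cor:hamming}
Let $|Z|\leq L^C$ and $1\leq a,b\leq L^C$. Assume that
$|Z(\omega)-Z(\omega')|\leq a\,n(\omega,\omega')+b$ for all $\omega,\omega'$ in an
event $\G$ of overwhelming probability. Then w.o.p.
\[
|Z-\E Z|\leq2b+aL^{d-\gamma+C\delta}.
\]
\end{corollary}

\begin{proof}
The function $F(\omega)=\inf_{\omega'\in\G}\{Z(\omega')+a\,n(\omega,\omega')\}$
depends only on the sites in $\B(0,4L^{1+\delta})$ and changes by at most $a$
when one of them is changed. On $\G$ we have $Z-b\leq F\leq Z$. By
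Lemma~\ref{l:hamming}, w.o.p.\ $|Z-\E F|\leq b+aL^{d-\gamma+C\delta}$. As $Z$ and
$F$ are polynomially bounded, the same bound holds for $|\E Z-\E F|$, up to
$o(1)$.
\end{proof}

\section{Proof of the comparison inequality}\label{sec:comparison}

In this section $\rho=\lceil L^\delta\rceil$ and $\Lambda=L^{1+\delta}$. We fix
$\omega\in\G_{L,\delta}$ and $g\in\T_{L,\delta}$, and let $v=R_Lg$ be the
minimizer for $\omega$. We first use $v$ as a trial function for $\omega'$.

\begin{lemma}\label{l:trial}
For any $\omega'$, the set
$D=(\cl(\omega')\setminus\cl(\omega))\cap\B(0,2\Lambda)$ satisfies
$|D|\leq C\rho^d\,n(\omega,\omega')$, and
\[
J_L^{\omega'}(g)\leq J_L^\omega(g)+1
+C\sum_{x\in D}\big((\osc_{x,2\rho}v)^2+\log^2L\big).
\]
\end{lemma}

\begin{proof}
A point of $D$ is either closed in $\omega$, or lies in a finite cluster of
$\omega$ which has a neighbor that is closed in $\omega$ and open in $\omega'$. By
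Definition~\ref{def:regular}(a), it is within distance $\rho+1$ of a site where
$\omega$ and $\omega'$ differ. This bounds $|D|$.

For $x\in\B(0,2\Lambda)$, let $\pi(x)$ be a nearest point of $\cl(\omega)$, so
that $|\pi(x)-x|\leq\rho$. Let $w=v\circ\pi$ in $\B(0,2\Lambda)$ and $w=0$
elsewhere. The functional in \eqref{eq:J} for $\omega'$, evaluated at $w$, is the
sum of
\[
(w(x)-w(y))^2+L^{-2}(w(x)-g(x))^2+L^{-2}(w(y)-g(y))^2
\]
over the edges $\{x,y\}$ of $\cl(\omega')$. Edges with no endpoint in
$\B(0,2\Lambda)$ contribute nothing. On edges with exactly one endpoint there,
$g=0$ and $|w|\leq C\Lambda^{d+1}e^{-L^\delta/4}$ by \eqref{eq:tails}, so together
they contribute at most $1$. The edges of $\cl(\omega)$ inside $\B(0,2\Lambda)$
contribute at most $J_L^\omega(g)$. Every remaining edge has an endpoint
$x\in D$, and by \eqref{eq:v} it contributes at most
$(\osc_{x,2\rho}v)^2+C\log^2L$.
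\end{proof}

To see that a sparse set $D$ carries little energy, we prove an estimate of
Meyers type. For Bernoulli percolation such an estimate appears in \cite{AD}.
Since we can afford to lose a factor $L^{C\delta}$, the Poincar\'e inequality on
the single scale $\rho$ suffices.

\begin{lemma}\label{l:meyers}
There is $q\in(1,2]$, depending only on $d$ and $K$, such that
\[
\sum_{x\in\B(0,2\Lambda)}(\osc_{x,2\rho}v)^{2q}\leq L^{d+C\delta}.
\]
\end{lemma}

\begin{proof}
For $z\in\Z^d$ with $|\rho z|\leq L^2$, let
$e(z)=\rho^{-d}\en_{\B(\rho z,K\rho)}(v)$, and let $\bar v(z)$ be the mean of $v$
over $\cl(\rho z,3\rho)$. By Definition~\ref{def:regular}(b),
\begin{equation}\label{eq:local}
\sum_{y\in\cl(\rho z,3\rho)}(v(y)-\bar v(z))^2\leq K\rho^{d+2}e(z).
\end{equation}
For neighbors $z,z'$, the corresponding sets have at least $\rho^d/K$ common
points. Hence
\begin{equation}\label{eq:coarse}
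(\bar v(z)-\bar v(z'))^2\leq C\rho^2\big(e(z)+e(z')\big).
\end{equation}

Write $\av_{z,m}$ for the average over $\B(z,m)$, and let $\lambda=6K$ and
$s=\frac d{d+2}$. Consider $z$ and $m\geq1$ with $|z|,m\leq C\Lambda/\rho$. We
apply \eqref{eq:cacc} with center $\rho z$ and $r=2Km\rho$. By \eqref{eq:v},
$r^2|\gen v|^2\leq L^{3\delta}$. Using \eqref{eq:local}, we get
\[
\av_{z,m}e\leq Cm^{-2}\av_{z,\lambda m}e
+C(m\rho)^{-2}\min_a\av_{z,\lambda m}(\bar v-a)^2+CL^{3\delta}.
\]
Since $\sum e\leq(\sum e^s)^{1/s}$, the first term on the right is at most
$C(\av_{z,\lambda m}e^s)^{1/s}$. The same is true of the second one, by
\eqref{eq:coarse} and the Sobolev--Poincar\'e inequality in a box of $\Z^d$,
\[
\min_a\av_{z,\lambda m}(\bar v-a)^2
\leq Cm^2\big(\av_{z,\lambda m}|\nabla\bar v|^{2s}\big)^{1/s}.
\]
Thus $f=e+L^{3\delta}$ satisfies the weak reverse H\"older inequality
\[
\av_{z,m}f\leq C_0\,(\av_{z,\lambda m}f^s)^{1/s},\qquad C_0=C_0(d,K).
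\]
Gehring's lemma, see for instance \cite[Theorem~3.22]{BB}, provides
$q\in(1,2]$ and $C$, depending only on $d,s,\lambda,C_0$, such that
$(\av_{0,M}f^q)^{1/q}\leq C\av_{0,CM}f$ whenever this inequality holds for all
boxes inside $\B(0,CM)$. We take $M=3\Lambda/\rho$. Since
$\en(v)\leq J_L(g)\leq\en(g)\leq C\Lambda^d$, we have $\av_{0,CM}e\leq C$, and so
$\av_{0,M}e^q\leq CL^{6\delta}$. Finally, by \eqref{eq:local},
$(\osc_{x,2\rho}v)^2\leq4K\rho^{d+2}e(z)$ whenever $|x-\rho z|\leq\rho$. Summing
the $q$-th powers gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $\theta=1-\frac1q$. By H\"older's inequality and Lemma~\ref{l:meyers}, the
sum in Lemma~\ref{l:trial} is at most $|D|^\theta(L^{d+C\delta})^{1-\theta}$. It
remains to insert the bound on $|D|$.
\end{proof}

\begin{corollary}\label{cor:conc}
For $f,g\in\T_{L,\delta}$, w.o.p.\ (uniformly in $f$ and $g$),
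\[
|J_L(f,g)-\E J_L(f,g)|\leq L^{d-\theta\gamma+C\delta},\qquad
|\langle f,1\rangle-\E\langle f,1\rangle|\leq L^{d+1-\gamma+C\delta}.
\]
\end{corollary}

\begin{proof}
For the first bound we may assume $f=g$, by polarization. We have
$t^\theta\leq L^{-\theta\gamma}+L^{(1-\theta)\gamma}t$ for all $t\geq0$. By
Theorem~\ref{thm:comparison}, Corollary~\ref{cor:hamming} thus applies to
$J_L(g)$ with $a=L^{(1-\theta)\gamma+C\delta}$ and
$b=L^{d-\theta\gamma+C\delta}$. By the bound on $|D|$ in Lemma~\ref{l:trial}, it
applies to $\langle f,1\rangle$ with $a=C\Lambda\rho^d$ and $b=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:liouville}}\label{sec:liouville}

\subsection{Moments of the resolvent}

For $x\in\cl$ let
\[
m_L(x)=\sum_yR_L(x,y)(y-x),\qquad Q_L(x)=\sum_yR_L(x,y)(y-x)\otimes(y-x),
\]
and set both to zero outside $\cl$. We show that the kernel $R_L$ has almost no
drift and an almost constant covariance.

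\begin{lemma}\label{l:moments}
There are $\beta\in(0,1)$ and a positive definite matrix $\Sigma$ such that,
w.o.p., if $0\in\cl$ then
\begin{equation}\label{eq:moments}
|m_L(0)|\leq L^{1-\beta},\qquad|Q_L(0)-L^2\Sigma|\leq L^{2-\beta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar\E Z=\E[d_0Z]/\E[d_0]$. By reversibility and stationarity,
$\bar\E R_L(0,y)=\bar\E R_L(0,-y)$, and in the same way
\begin{equation}\label{eq:sym}
\bar\E\,m_L(0)=0,\qquad\bar\E[R_LZ(0)]=\bar\E Z(0)
\end{equation}
for every bounded translation covariant field $Z$.

Let $\eps=\theta\gamma/(2d+2)$, $\beta=s_0\eps/5$, $r=L^{1-\eps}$, and
$f(x)=(2r-|x|)_+$. On $\G_{L,\delta}$ we have $\langle f,1\rangle\geq r^{d+1}/K$.
Take $g\in\T_{L,\delta}$ with $g(0)=0$, and let $v=R_Lg$. By \eqref{eq:osc} with
$R=L$ and by \eqref{eq:v}, $\osc_{2r}v\leq CL^{1-s_0\eps}\log L$. Also $|g|\leq2r$
on the support of $f$. Therefore, on $\G_{L,\delta}\cap\{0\in\cl\}$,
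\[
v(0)=\frac{\langle f,v-g\rangle}{\langle f,1\rangle}+O(L^{1-s_0\eps}\log L).
\]
The fraction is $O(L\log L)$, and its numerator equals $-L^2J_L(f,g)$. By
Corollary~\ref{cor:conc}, it is w.o.p.\ within
$L^{1-\theta\gamma+(d+1)\eps+C\delta}$ of the ratio of the expectations. For
small $\delta$ it follows that w.o.p., if $0\in\cl$, then $v(0)$ is within
$L^{1-4\beta}$ of a constant, and hence within $3L^{1-4\beta}$ of $\bar\E v(0)$.

There are functions in $\T_{L,\delta}$ which agree in $\B(0,\frac12L^{1+\delta})$
with $cy_i$ and with $cL^{-1-\delta}y_iy_j$, respectively. By \eqref{eq:tails},
the values outside this box affect $v(0)$ by $o(1)$. Taking $\delta<\beta$ and
writing $\bar Q_L=\bar\E Q_L(0)$, we find that w.o.p., if $0\in\cl$,
\begin{equation}\label{eq:moments2}
|m_L(0)|\leq L^{1-2\beta},\qquad|Q_L(0)-\bar Q_L|\leq L^{2-2\beta}.
\end{equation}

Now let $L\leq L'\leq2L$ and $t=(L/L')^2$. The resolvent identity reads
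$R_{L'}=tR_L+(1-t)R_LR_{L'}$. Taking second moments and using \eqref{eq:sym},
\[
\bar Q_{L'}=\bar Q_L+(1-t)\bar Q_{L'}
+(1-t)\,\bar\E\sum_yR_L(0,y)\big(y\otimes m_{L'}(y)+m_{L'}(y)\otimes y\big).
\]
The last term is $O(L^{2-2\beta}\log L)$ by \eqref{eq:tails} and
\eqref{eq:moments2}. Hence
$|\bar Q_{L'}/L'^2-\bar Q_L/L^2|\leq CL^{-2\beta}\log L$. So $\bar Q_L/L^2$
converges at this rate to a matrix $\Sigma$, and \eqref{eq:moments} follows. By
Fatou's lemma, $\Sigma$ dominates the covariance matrix in
Theorem~\ref{thm:regular}, so it is positive definite.
\end{proof}

\subsection{Harmonic approximation}

We use $R_Lf$ as a perturbed test function, in the manner of \cite{Ku}. Given
$N$, let $L=N^{1-\beta/4}$ and $\kappa=\beta/5$. Let $\HH_N$ be the event that
$\G_{N,1/20}$ occurs and that \eqref{eq:moments} holds at every point of
$\cl(0,N^3)$. It has overwhelming probability.

Let $f\in C^3(\R^d)$ satisfy $|\nabla^jf|\leq N^{-j}$ for $j=1,2,3$. By Taylor's
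formula and \eqref{eq:tails},
\[
\gen R_Lf=L^{-2}(R_Lf-f)
=L^{-2}\Big(m_L\cdot\nabla f+\tfrac12\operatorname{tr}(Q_L\nabla^2f)\Big)
+O(N^{-3}L\log^3L).
\]
Since $NL^{-1-\beta}+L^{-\beta}+N^{-1}L\log^3L=o(N^{-\kappa})$, on $\HH_N$ we have
for all such $f$
\begin{equation}\label{eq:test}
|R_Lf-f|\leq N^{-\kappa}\ \text{ on }\cl,\qquad
|\gen R_Lf-\A f|\leq N^{-2-\kappa}\ \text{ on }\cl(0,N^3).
\end{equation}
Suppose in addition that $\A f=0$ on a set $D\subset\B(0,N)$, and let $T$ be the
exit time of $Y$ from $D$. Dynkin's formula for $R_Lf$ and
Definition~\ref{def:regular}(d) give
\begin{equation}\label{eq:exit}
|\mathrm E_xf(Y_T)-f(x)|\leq CN^{-\kappa},\qquad x\in\cl\cap D.
\end{equation}

\begin{lemma}\label{l:approx}
There is $\alpha\in(0,1)$ such that the following holds on $\HH_N$.
\begin{enumerate}[(a)]
\item For every $h$ harmonic in $\B(0,N)$ there is a function $\bar h$ on
$\{|z|_2<N/2\}$ with $\A\bar h=0$, $|\bar h|\leq C\|h\|_N$, and
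$\|h-\bar h\|_{N/(4d)}\leq N^{-\alpha}\|h\|_N$.
\item For every polynomial $p$ with $\A p=0$ there is $h$ harmonic in $\B(0,N)$
with $\|h-p\|_N\leq N^{-\alpha}\sup_{|z|\leq3N}|p(z)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (b), take $D=\B(0,N-1)$ and $h(x)=\mathrm E_xp(Y_T)$, and apply
\eqref{eq:exit} to a multiple of $p$, smoothly cut off between $|z|=\frac32N$ and
$|z|=2N$.

For (a), assume $\|h\|_N=1$. By \eqref{eq:osc},
$|h(x)-h(y)|\leq C_1((|x-y|+\sqrt N)/N)^{s_0}$ for $x,y\in\cl(0,N/2)$. The
function
\[
H(z)=\min_{x\in\cl(0,N/2)}\big\{h(x)+C_1(|z-x|/N)^{s_0}\big\},\qquad z\in\R^d,
\]
therefore satisfies $|H(z)-H(z')|\leq C_1(|z-z'|/N)^{s_0}$, and
$|H-h|\leq CN^{-s_0/2}$ on $\cl(0,N/2)$. Let $\bar h$ solve $\A\bar h=0$ in the
ball $O=\{|z|_2<N/2\}$ with boundary values $H$. For $z_0\in\partial O$, the
function $b(z)=(N^{-2}(z_0-z)\cdot z_0)^{s_0/2}$ is concave and at least
$c(|z-z_0|/N)^{s_0}$ in the closure of $O$. By the maximum principle,
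$|\bar h-H(z_0)|\leq Cb$. Consequently
\begin{equation}\label{eq:barrier}
|\bar h(z)-H(z)|\leq C\big(\operatorname{dist}(z,\partial O)/N\big)^{s_0/2},
\qquad z\in O.
\end{equation}

Let $\eps=N^{-\kappa/4}$ and $D=\{x\in\Z^d:|x|_2\leq(\frac12-\eps)N\}$. Multiply
$\bar h$ by a smooth function which equals $1$ for
$|z|_2\leq(\frac12-\frac\eps2)N$ and $0$ for $|z|_2\geq(\frac12-\frac\eps4)N$. By
the interior estimates for $\bar h$, this can be done so that the product $f$
satisfies $|\nabla^jf|\leq C\eps^{-3}N^{-j}$ for $j\leq3$. By \eqref{eq:exit},
$|\mathrm E_x\bar h(Y_T)-\bar h(x)|\leq C\eps$ on $\cl\cap D$. On the other hand,
$h(x)=\mathrm E_xh(Y_T)$, and $|h(Y_T)-\bar h(Y_T)|\leq C\eps^{s_0/2}$ by
\eqref{eq:barrier}. Thus any $\alpha<\kappa s_0/8$ will do.
\end{proof}

By the Borel--Cantelli lemma, almost surely $\HH_N$ occurs for all large
integers $N$. We fix such a configuration for the rest of this section, and
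allow constants to depend on it.

\begin{proof}[Proof of Theorem~\ref{thm:liouville}(b)]
Let $N=\lceil\sqrt t\rceil$, and let $W$ be a Brownian motion with covariance
$\Sigma$. Let $F$ and its derivatives up to order three be bounded by $1$, and put
$f_s(x)=\mathrm EF((x+W_{t-s})/\sqrt t)$. Then $\partial_sf_s=-\A f_s$ and
$|\nabla^jf_s|\leq CN^{-j}$, so that
\[
\frac{d}{ds}\mathrm E_0[R_Lf_s(Y_s)]
=\mathrm E_0\big[(\gen R_Lf_s-R_L\A f_s)(Y_s)\big].
\]
By \eqref{eq:v}, $|R_L\A f_s-\A f_s|\leq CN^{-3}L\log L$. Together with
\eqref{eq:test}, this bounds the integrand by $CN^{-2-\kappa}$ on $\cl(0,N^3)$. It
is bounded everywhere, and $Y$ makes more than $N^3$ jumps before time $t$ with
probability at most $e^{-N}$. Integrating over $s\in[0,t]$, we get
$|\mathrm E_0F(Y_t/\sqrt t)-\mathrm EF(W_1)|\leq CN^{-\kappa}$.

The $\eps$-neighborhood of the boundary of a convex set has Gaussian measure at
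most $C\eps$, uniformly in the set. Smoothing its indicator from above and from
below on the scale $\eps$, we obtain the bound $C\eps+C\eps^{-3}N^{-\kappa}$. We
take $\eps=N^{-\kappa/4}$, and note that $\alpha<\kappa/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}(a)]
All polynomials in this proof satisfy $\A p=0$. A \emph{lift} of a homogeneous
polynomial $p$ of degree $j$ is a harmonic function $\hat p$ on $\cl$ with
$\|\hat p-p\|_r=O(r^{j-\alpha})$. We show by induction on the degree that lifts
exist. Constants are their own lifts.

Assume that lifts exist in all degrees $j\leq k$. Choose them for a basis, extend
linearly to the polynomials $p=\sum_{j\leq k}p_j$ of degree at most $k$, and call
the resulting space of functions $V_k$. For large $r$, every point of $\B(0,r)$ is
within $\sqrt r$ of $\cl$. Hence, with $|p_j|$ any fixed norm of the homogeneous
part $p_j$, for $r\geq r_0$,
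\begin{equation}\label{eq:norms}
\|\hat p-p\|_r\leq Cr^{-\alpha}\sum_j|p_j|r^j,\qquad
c\sum_j|p_j|r^j\leq\|\hat p\|_r\leq C\sum_j|p_j|r^j .
\end{equation}
In particular $p\mapsto\hat p$ is injective, and
\begin{equation}\label{eq:doubling}
\|g\|_R\leq C(R/r)^k\|g\|_r\qquad\text{for }g\in V_k,\ R\geq r\geq r_0.
\end{equation}

We claim that for $s\in(k,k+1)$, after increasing $r_0$, every $h$ harmonic in
$\B(0,R)$ admits $g\in V_k$ with
\begin{equation}\label{eq:excess}
\|h-g\|_r\leq C(r/R)^s\|h\|_R\qquad\text{for all }r\in[r_0,R].
\end{equation}
Let $X(r)=\min_{g\in V_k}\|h-g\|_r$, attained at $g^r$. Apply
Lemma~\ref{l:approx}(a) to $h-g^r$ in $\B(0,r)$, and let $p$ be the Taylor
polynomial of degree $k$ at $0$ of the resulting $\bar h$. Then
$\sum_j|p_j|r^j\leq CX(r)$, and for $\tau\leq\frac1{4d}$,
\[
X(\tau r)\leq\|h-g^r-\hat p\|_{\tau r}\leq C(\tau^{k+1}+r^{-\alpha})X(r).
\]
For small $\tau$ and large $r_0$, the factor on the right is at most $\tau^s$.
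Hence $X(r)\leq C(r/R)^s\|h\|_R$ on $[r_0,R]$. For $r\leq r'\leq\min(2r,R)$ this
gives $\|g^{r'}-g^r\|_r\leq C(r/R)^s\|h\|_R$. We sum these differences over
dyadic scales, using \eqref{eq:doubling} and $s>k$, and obtain
\eqref{eq:excess} with $g=g^{r_0}$.

Now let $p$ be homogeneous of degree $k+1$, and put $a=k+1-\alpha$. Fix
$s\in(a,k+1)$ and $n_0$ with $2^{n_0}\geq r_0$. For $n\geq n_0$,
Lemma~\ref{l:approx}(b) gives $h_n$ harmonic in $\B(0,2^n)$ with
$\|h_n-p\|_{2^n}\leq C2^{na}$. Let $g_n\in V_k$ be the function given by
\eqref{eq:excess} for $h_{n+1}-h_n$ and $R=2^n$. Then
$\|g_n\|_{2^n}\leq C2^{na}$. On $\cl(0,2^m)$ define
\[
\hat p=h_m-\sum_{n_0\leq n<m}g_n+\sum_{n\geq m}(h_{n+1}-h_n-g_n).
\]
By \eqref{eq:doubling} and \eqref{eq:excess}, the series converges and
\[
\|\hat p-p\|_{2^m}\leq C2^{ma}+C\sum_{n<m}2^{(m-n)k+na}
+C\sum_{n\geq m}2^{(m-n)s+na}\leq C2^{ma},
\]
because $k<a<s$. The definition does not depend on $m$, so $\hat p$ is a lift of
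$p$. This completes the induction.

Finally, let $h$ be harmonic with $h(x)=o(|x|^{k+1})$. We use \eqref{eq:excess}
for $V_{k+1}$ with $s=k+\frac32$, and let $R\to\infty$. This shows that $h$ agrees
on every large box with an element of $V_{k+1}$. By \eqref{eq:norms}, this
element does not depend on the box, and its part of degree $k+1$ vanishes. So the
space in question is $V_k$. Its dimension is that of the space of polynomials of
degree at most $k$ with $\A p=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:corrector}}\label{sec:corrector}

\subsection{The upper bounds}

We first improve the exponent $\theta$ in Corollary~\ref{cor:conc} to $1$. Let
$\G'_{L,\delta}$ be the event that $\G_{L,\delta}$ occurs, together with the
translates of $\HH_N$ to all $x\in\B(0,L^2)$, for all integers
$N\in[L^\delta/2,L^2]$. It has overwhelming probability. On this event,
Lemma~\ref{l:approx}(a) and the gradient estimate for $\bar h$ show that every $h$
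harmonic in $\B(x,r)$, with $|x|\leq L^2$ and $L^\delta\leq r\leq L^2$, satisfies
\[
\osc_{x,\tau r}h\leq C(\tau+r^{-\alpha})\osc_{x,r}h
\leq\tau^{1-\delta}\osc_{x,r}h
\]
for a small $\tau=\tau(\delta)$. By Lemma~\ref{l:osc},
\begin{equation}\label{eq:lip}
\text{on $\G'_{L,\delta}$, \eqref{eq:osc} holds with $s=1-\delta$, for
$|x|\leq L^2$ and $L^\delta\leq r\leq R\leq L^2$.}
\end{equation}

\begin{lemma}\label{l:sharp}
If $f$ is $1$-Lipschitz and supported in $\B(0,L)$, then
$\langle f,m_L\rangle\prec L^{d+2-\gamma}$, uniformly in $f$.
\end{lemma}

\begin{proof}
Let $g\in\T_{L,\delta}$. By \eqref{eq:lip} with $R=L$ and by \eqref{eq:v}, on
$\G'_{L,\delta}$ we have $\osc_{x,2\rho}R_Lg\leq L^{3\delta}$ for all
$|x|\leq L^2$. Lemma~\ref{l:trial} now gives
\[
|J_L^{\omega'}(g)-J_L^\omega(g)|\leq L^{C\delta}n(\omega,\omega')+1,
\qquad\omega,\omega'\in\G'_{L,\delta}.
\]
By Corollary~\ref{cor:hamming} and polarization, w.o.p.\
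$|J_L(f,g)-\E J_L(f,g)|\leq L^{d-\gamma+C\delta}$. Choose $g$ equal to $cy_i$ in
$\B(0,\frac12L^{1+\delta})$. By \eqref{eq:tails} and \eqref{eq:bilinear}, the
$i$-th coordinate of $c\langle f,m_L\rangle$ equals $-L^2J_L(f,g)+o(1)$, uniformly
in the configuration. It has mean zero by \eqref{eq:sym}. Since $\delta$ is
arbitrary, the lemma follows.
\end{proof}

The corrector will be a limit of the functions $m_L$. By \eqref{eq:v},
\begin{equation}\label{eq:mL}
\gen(\mathrm{id}+m_L)=L^{-2}m_L,\qquad|m_L|\leq CL\log L .
\end{equation}
Let $\psi_L=m_{2L}-m_L$, and suppose that $m_L(0)\prec L^\sigma$ for some
$\sigma\geq0$. By \eqref{eq:mL},
$\|\psi_L\|_L+L^2\|\gen\psi_L\|_L\prec L^\sigma$. Since \eqref{eq:lip} is
available for every $\delta$,
\begin{equation}\label{eq:oscpsi}
\osc_r\psi_L\prec rL^{\sigma-1},\qquad\text{uniformly in }1\leq r\leq L.
\end{equation}
For $\eps\in(0,1)$, let $r=L^{1-\eps}$ and $f(x)=(2r-|x|)_+$. Then
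$|\psi_L(0)|\leq\osc_{2r}\psi_L+|\langle f,\psi_L\rangle|/\langle f,1\rangle$, and
w.o.p.\ $\langle f,1\rangle\geq r^{d+1}/K$. By \eqref{eq:oscpsi} and
Lemma~\ref{l:sharp}, applied on the scales $L$ and $2L$,
\begin{equation}\label{eq:psi}
\psi_L(0)\prec L^{\sigma-\eps}+L^{1-\gamma+(d+1)\eps}.
\end{equation}

Now let $\sigma$ be the smallest nonnegative number with $m_L(0)\prec L^\sigma$.
It exists by \eqref{eq:mL} and the definition of $\prec$. We claim that
\begin{equation}\label{eq:sigma}
\sigma\leq(1-\gamma)_+=\Big(2-\frac d2\Big)_+ .
\end{equation}
If not, then \eqref{eq:psi} with a small $\eps$ gives $\psi_L(0)\prec L^{\sigma'}$
for some $\sigma'\in[0,\sigma)$. For any $\delta$, write
$m_L=m_{2^{-j}L}+\sum_{i=1}^j\psi_{2^{-i}L}$, where
$2^{-j}L\in[L^\delta,2L^\delta)$, and bound the first term by \eqref{eq:mL}. This
shows that $m_L(0)\prec L^{\sigma'}$, a contradiction.

All these variables are polynomially bounded, so the estimates pass to moments.
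For $\delta>0$, $p<\infty$ and $L\geq N$,
\[
\E[\|m_L\|_N^p]^{1/p}\leq CL^{\sigma+\delta},\qquad
\E[(\osc_N\psi_L)^p]^{1/p}\leq CNL^{\sigma-1+\delta}.
\]
As $\sigma\leq\frac12$, the second bound is summable over $L=2^n$. Hence, almost
surely, $m_{2^n}(x)-m_{2^n}(y)$ converges for all $x,y\in\cl$. The limit has the
form $\chi(x)-\chi(y)$, and $\mathrm{id}+\chi$ is harmonic by \eqref{eq:mL}.
Starting the sum at the scale $2^n\in[N,2N)$, we obtain
\[
\E[(\osc_N\chi)^p]^{1/p}\leq CN^{\sigma+\delta}.
\]
By the Borel--Cantelli lemma $\chi$ is sublinear, so it is the corrector. With
\eqref{eq:sigma}, this proves (b) and the upper bound in (a).

If $d\geq5$, then $\gamma>1$ and $\sigma=0$. With $\eps=\frac{\gamma-1}{d+2}$,
\eqref{eq:psi} becomes $\psi_L(0)\prec L^{-\eps}$. Thus $m_{2^n}(x)$ itself
converges, almost surely and in every $L^p$. The limit is translation covariant,
which proves (c).

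\subsection{The lower bound}

Let $d=3$ and $U=\mathrm{id}+\chi$. A sprinkling of density $N^{-1/2}$ in a box of
size $N$ changes the law of the configuration only by a density with bounded
second moment. We show that it nevertheless changes the energy of $U$ by so much
that the corrector cannot be small both before and after. The first step is
deterministic.

\begin{lemma}\label{l:pair}
Let $\cl_-\subset\cl_+$ be infinite connected subsets of $\Z^3$ with
$\cl_+\setminus\cl_-\subset\B(0,M)$, where $M$ is large. Let $U_\pm$ be harmonic
on $\cl_\pm$, with $|U_\pm(x)-x|\leq t\leq M$ on $\cl_\pm\cap\B(0,10M)$. Let
$w=U_+-U_-$ on $\cl_-$. Call the edges of $\cl_-$ \emph{old} and the other edges
of $\cl_+$ \emph{new}. Then
\begin{equation}\label{eq:pair}
\sum_{\text{\rm new edges}}|\nabla U_+|^2
+\sum_{\text{\rm old edges in }\B(0,2M)}|\nabla w|^2\leq CtM^2.
\end{equation}
\end{lemma}

\begin{proof}
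We treat each coordinate separately. Let $\eta(x)=(5-|x|/M)_+\wedge1$, and let
$\en^\pm$ be the Dirichlet forms of $\cl_\pm$. By harmonicity,
\[
0=\en^+(U_+,\eta U_+)-\en^-(U_-,\eta U_+)-\en^-(U_-,\eta w).
\]
We have $\nabla(\eta f)=\bar\eta\,\nabla f+\bar f\,\nabla\eta$, where the bar
denotes the mean over the two endpoints of an edge. As $\eta=1$ on the new edges,
the identity becomes
\[
\sum_{\text{new}}(\nabla U_+)^2+\sum_{\text{old}}\bar\eta\,(\nabla w)^2
=\sum_{\text{old}}\nabla\eta\,\big(\bar w\,\nabla U_--\bar U_+\nabla w\big).
\]
The edges with $\nabla\eta\neq0$ are covered by a bounded number of boxes
$\B(x,M/2)$ with $\B(x,3M/2)\subset\B(0,10M)\setminus\B(0,2M)$. In this region
both $U_-$ and $w$ are harmonic on $\cl_-$. By \eqref{eq:cacc}, the sums of
$(\nabla U_-)^2$ and of $(\nabla w)^2$ over these edges are at most $CM^3$ and
$Ct^2M$, respectively. Since $|\nabla\eta|\leq1/M$, $|\bar w|\leq2t$ and
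$|\bar U_+|\leq CM$, the Cauchy--Schwarz inequality bounds the right hand side by
$CtM^2$.
\end{proof}

Next we single out places where a change of the configuration contributes to
\eqref{eq:pair}. Fix an integer $k$.

In cases (V) and (G), call $x\in\cl$ \emph{marked} if it has a neighbor $y\in\cl$
with $|U(x)-U(y)|\geq1/k$, and let $\Gamma_x=\{x\}$. In case (G) we require in
addition that $|\zeta_x|\leq k$, with $\zeta$ as in \eqref{eq:split}.

In case (I) we have $\cl=\set$, see \cite{Sz}. Call $x\in\cl$ \emph{marked} if
there is $y\in\cl$ with $|U(x)-U(y)|\geq1/k$ which is joined to $x$ by two paths
of length at most $k$: one inside $\cl$, and one of length at least two whose
inner vertices all lie outside $\cl$. We choose such paths by a fixed rule, and
let $\Gamma_x$ be the set of inner vertices of the second one.

The marked vertices form a stationary set. We claim that it has positive density
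if $k$ is large. In cases (V) and (G) this holds because $U$ is not constant.
Suppose that it fails for every $k$ in case (I). Then almost surely $U$ is constant
on the outer boundary of each component of $\Z^3\setminus\cl$. Extend $U$ to each
component by this constant. The extension is harmonic on the full lattice
$\Z^3$. It equals $x+o(|x|)$, because the distance from $x$ to $\cl$ is $o(|x|)$.
By the Liouville theorem on $\Z^3$, it equals $x$ plus a constant. This is
impossible, since it is constant along the edges which leave $\cl$. We fix $k$
such that the density is positive.

\begin{lemma}\label{l:sprinkle}
For large $N$, the configuration $\omega$ can be coupled with a configuration
$\tilde\omega$ so that $\tilde\omega\geq\omega$ in case {\rm(I)},
$\tilde\omega\leq\omega$ in cases {\rm(V)} and {\rm(G)}, and the following holds.
Let $\Delta$ be the set where the two differ, and $Z$ the number of marked
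$x\in\B(0,N)$ with $\Gamma_x\subset\Delta$. Then
\begin{enumerate}[(a)]
\item $\P[\tilde\omega\in E]\leq C\,\P[\omega\in E]^{1/2}$ for all events $E$;
\item $\E|\Delta|^2\leq CN^5$, and for every $\delta>0$, w.o.p.\
$\Delta\subset\B(0,N^{1+\delta})$;
\item $\E Z\geq cN^{5/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eps=N^{-1/2}$. By the Cauchy--Schwarz inequality, (a) follows if the
modified process has a density with bounded second moment with respect to the
original one.

In case (G), let $\eta(x)=(2-|x|/N)_+\wedge1$, and let $\tilde\omega$ be the level
set of $\Phi-\eps\eta$. By the Cameron--Martin formula, the density has second
moment at most $\exp(C\eps^2\sum|\nabla\eta|^2)\leq C$. We have
$\Delta=\{x:\ell\leq\Phi_x<\ell+\eps\eta(x)\}\subset\B(0,2N)$. Given $\zeta$, the
sites belong to $\Delta$ independently, each with probability at most $C\eps$.
This gives (b). Given $\zeta$ and $\omega$, a marked site of $\B(0,N)$ belongs to
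$\Delta$ with probability at least $c\eps$, because $|\zeta_x|\leq k$. This gives
(c).

In cases (I) and (V), an additional trajectory would change the configuration far
from the box, so we add loops instead. The number $\mathcal M$ of trajectories
which visit $\B(0,N)$ is Poisson with mean of order $N$. After their first
entrance they are independent simple random walks, given the entrance points and
the rest of the process. We select each of these walks $X$ independently with
probability $\eps$. For a selected walk, we choose $i\in[1,N^2]$ and
$j\in[N^2,2N^2)$ uniformly, and insert at time $i$ an independent random walk
bridge of length $2j$ from $X_i$ to itself. Let $\tilde\omega$ be the resulting
configuration. The number of loops is Poisson with mean of order $N^{1/2}$, and
each has length at most $4N^2$. This and the Gaussian tails of random walk
displacements give (b).

Let $p_n$ be the transition kernel of the walk on $\Z^3$. A walk with a bridge of
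length $2j$ inserted at time $i$ is a simple random walk conditioned on
$X_i=X_{i+2j}$. So a selected walk has the density
\[
\varrho=N^{-4}\sum_{i,j}\frac{\mathbf 1\{X_i=X_{i+2j}\}}{p_{2j}(0,0)}
\leq\frac CN\sum_x\lambda(x)\lambda'(x),
\]
where $\lambda$ and $\lambda'$ count the visits during the time intervals
$[1,N^2]$ and $[2N^2,5N^2]$. Given the first $N^2$ steps, the mean of
$\lambda'(x)\lambda'(y)$ is at most $CN^{-1}G(x,y)$. Therefore
\[
\mathrm E\varrho^2\leq\frac C{N^3}\sum_{i,i'\leq N^2}\mathrm E\,G(X_i,X_{i'})
\leq\frac C{N^3}\sum_{i,i'\leq N^2}(1+|i-i'|)^{-1/2}\leq C.
\]
The density of the whole modified process is the product of
$1+\eps(\varrho-1)$ over the $\mathcal M$ walks. Its second moment is at most
$\E(1+C\eps^2)^{\mathcal M}\leq C$, which gives (a).

For (c), fix a path of length at most $k$ starting at some $x\in\B(0,N)$, and a
point $y\in\B(0,2N)$. A simple random walk from $y$ makes on average at least
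$c/N$ visits to $x$ before time $N^2/2$. Since $G(0,0)<\infty$, it visits $x$ by
then with probability at least $c/N$. With conditional probability at least $c$, it
then follows the given path and stays in $\B(0,4N)$ until time $N^2$. By the local
limit theorem, the first $N^2$ steps of a bridge of length $2j$ from $y$ have
density at least $c$ with respect to the walk, on the paths which end in
$\B(0,4N)$. So the bridge covers the given path with probability at least $c/N$.

With probability tending to one, at least $cN$ of the $\mathcal M$ walks stay in
$\B(0,2N)$ up to time $N^2$. Condition on the original trajectories, and suppose
that this event occurs. Then every marked $x\in\B(0,N)$ satisfies
$\Gamma_x\subset\Delta$ with probability at least $1-(1-c\eps/N)^{cN}\geq c\eps$.
As the marked vertices have positive density, (c) follows.
\end{proof}

We can now conclude. Since $Z\leq C|\Delta|$, the Paley--Zygmund inequality gives
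\[
\P[Z\geq cN^{5/2}]\geq c.
\]
By Lemma~\ref{l:sprinkle}(a), $\tilde\omega$ also has almost surely a unique
infinite cluster and a corrector. Denote the two clusters by $\cl_-\subset\cl_+$,
their correctors by $\chi_\pm$, and let $U_\pm=\mathrm{id}+\chi_\pm$ and
$M=3N^{1+\delta}$. By Theorem~\ref{thm:regular} and Lemma~\ref{l:sprinkle}(a,b),
w.o.p.\ $\Delta\subset\B(0,N^{1+\delta})$ and the box $\B(0,N^{1+\delta}+1)$ is
regular in both configurations. Then $\cl_+\setminus\cl_-\subset\B(0,M)$, as in the
proof of Lemma~\ref{l:trial}.

The left hand side of \eqref{eq:pair} is at least $cZ$. Indeed, let $x$ be counted
by $Z$, and let $y$ be as in the definition of a marked vertex. In cases (V) and
(G), $U=U_+$ and $\{x,y\}$ is a new edge with $|\nabla U_+|\geq1/k$. In case (I),
$U=U_-$ and
\[
\tfrac1k\leq|U_-(x)-U_-(y)|\leq|U_+(x)-U_+(y)|+|w(x)-w(y)|.
\]
The first difference on the right is a sum of increments along at most $k$ new
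edges, and the second along at most $k$ old edges. In all cases, an edge within
distance $k$ of $x$ contributes at least $c$ to \eqref{eq:pair}, and each edge is
used by a bounded number of vertices $x$.

Let $t=\max_\pm\osc_{10M}\chi_\pm$, and normalize $\chi_\pm$ to vanish at a point
of $\cl_-\cap\B(0,10M)$. By Lemma~\ref{l:pair}, with probability at least $c$,
either $t>M$ or $cN^{5/2}\leq CtM^2$. In both cases $t\geq cN^{\frac12-2\delta}$. So
this lower bound on the oscillation has probability at least $c$ for one of
$\omega$ and $\tilde\omega$. By Lemma~\ref{l:sprinkle}(a), in either case
\[
\P\big[\osc_{30N^{1+\delta}}\chi\geq cN^{\frac12-2\delta}\big]\geq c
\]
for all large $N$. Since $\delta>0$ is arbitrary, the lower bound in
Theorem~\ref{thm:corrector}(a) follows. \qed

\begin{remark}
\begin{enumerate}[(a)]
\item Apart from the lower bound, the proofs use the models only through
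stationarity, Theorem~\ref{thm:regular} and Lemma~\ref{l:hamming}. They apply to
every model in the class of \cite{DRS} with $d\geq3$ for which
Lemma~\ref{l:hamming} holds with some $\gamma\in(0,\frac d2]$. For such a model
Theorem~\ref{thm:liouville} holds, the corrector grows at most like
$N^{(1-\gamma)_++o(1)}$, and it is stationary if $\gamma>1$.
\item The factors $N^{o(1)}$ in Theorem~\ref{thm:corrector} are not determined
here. In particular, we do not decide whether a stationary corrector exists for
$d=4$. The exponent $\alpha$ in Theorem~\ref{thm:liouville} is not explicit, and we
do not claim that it is optimal.
\end{enumerate}
\end{remark}

\end{document}
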